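\documentclass[letterpaper,11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ac}{\mathcal{A}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{On Dimension Reduction from $\ell_1$ to Arbitrary Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Johnson--Lindenstrauss lemma compresses any $n$ points of $\ell_2$ to $O(\log n)$ dimensions. It also explains why the number of rows of a model-based RIP-$2$ matrix is governed by the logarithm of the size of the model. The $\ell_1$ analogues of both statements are false. However, the known lower bounds either require the compression to be linear or restrict the norm placed on the compressed vectors.

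We remove both restrictions. We construct an $n$-point subset of $\ell_1$ such that \emph{any} embedding of it into \emph{any} normed space of polylogarithmic dimension has distortion at least $(\log n)^{1/2-o(1)}$. This is tight up to the $o(1)$ term. For the same set, constant distortion requires dimension $\exp(\Omega((\log n)^{1/4}))$. In the other direction, we show that every $n$-point subset of $\ell_1$ embeds with distortion $1+\eps$ into some normed space of dimension $n^{o(1)}$, which is known to be impossible when the target is $\ell_1$.
\end{abstract}

\section{Introduction}

A common way to compress a signal $x\in\Rbb^N$ is to store a sketch $Ax$, where $A$ is a matrix with $m\ll N$ rows. This is useful when $x$ is known to be close to a \emph{model}, that is, to a fixed set of signals $\Mc\subseteq\Rbb^N$. The $\ell_1/\ell_1$ recovery problem asks for a matrix $A$ such that, for every $x$, the sketch $Ax$ determines a vector $x^*$ with
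\begin{equation}
\label{e:recovery}
\|x-x^*\|_1\le C\cdot\min_{x'\in\Mc}\|x-x'\|_1 .
\end{equation}
The usual approach is to find a matrix that approximately preserves distances within $\Mc$. For the $\ell_p$ norm this is the model-based Restricted Isometry Property, or RIP-$p$.

For $p=2$ a small model always has a short sketch. Any $n$ points can be mapped to dimension $O(\log n)$~\cite{JL84}, and a model with $n$ admissible supports of size $k$ has a RIP-$2$ matrix with $O(k+\log n)$ rows~\cite{BCDH10}. Indyk and Razenshteyn~\cite{IR13} showed that this principle fails for $p=1$: the tree-sparse model has $2^{O(k)}$ supports, yet it has no RIP-$1$ matrices with $O(k)$ rows. This gave evidence, but not a proof, that recovery itself is hard. The reason is that RIP-$1$ measures the sketch in the $\ell_1$ norm, while a decoder may use any norm it likes. In fact, \eqref{e:recovery} is equivalent to a version of RIP-$1$ in which the norm on $\Rbb^m$ is arbitrary (Appendix~\ref{s:recovery}).

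The same restriction appears in the lower bounds for non-linear maps. After Charikar and Sahai~\cite{CS02} ruled out linear dimension reduction in $\ell_1$, Brinkman and Charikar~\cite{BC05} found $n$-point subsets of $\ell_1$ that embed into $\ell_1^m$ with distortion $D$ only if $m\ge n^{\Omega(1/D^2)}$ (see also~\cite{LN04}). For $D=1+\eps$ the lower bound is $n^{1-O(1/\log(1/\eps))}$~\cite{ACNN11}. Naor, Pisier and Schechtman~\cite{NPS18} extended the first bound to targets that are subspaces of the nuclear norm. All of these proofs use the geometry of the particular target. They leave open whether the obstacle lies in the data or merely in the choice of the norm:
\begin{quote}
\emph{Does every $n$-point subset of $\ell_1$ embed with constant distortion into some normed space of dimension $(\log n)^{O(1)}$?}
\end{quote}

Johnson and Lindenstrauss~\cite{JL84} asked the analogous question for general metric spaces. There the optimal dimension is $n^{\Theta(1/D)}$ for constant $D$~\cite{JLS87,Mat96}; see~\cite{Nao18} for a survey. The lower bounds rely on graphs of high girth~\cite{Mat96} or on expanders~\cite{Nao17}, and do not apply to subsets of $\ell_1$. For such subsets we are not aware of an earlier lower bound better than the volume bound $\Omega(\log n)$, or of an earlier subpolynomial upper bound.

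\paragraph{Our results} We answer the question in the negative, and we find the best distortion achievable in polylogarithmic dimension up to lower-order factors.

\begin{enumerate}
\item We construct an $n$-point set $X\subset\ell_1$ such that every embedding of $X$ into a normed space of dimension $\exp((\log n)^{o(1)})$ has distortion at least
\[
(\log n)^{1/2-o(1)} .
\]
Distortion $O(\sqrt{\log n})$ is achievable in $\ell_2^{O(\log n)}$, by the theorem of Chang, Naor and Ren~\cite{CNR24} followed by~\cite{JL84}. So, throughout this range of dimensions, no norm is substantially better than the Euclidean one, even if it is designed for the given data. For the same set, distortion $D$ requires dimension
\[
\exp\left(\Omega\left((\log n)^{1/4}/D\right)\right).
\]
\item We show that for every fixed $\eps>0$, every $n$-point subset of $\ell_1$ embeds with distortion $1+\eps$ into a normed space of dimension
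\[
n^{O(\log\log\log n/\log\log n)}=n^{o(1)} .
\]
Thus the polynomial lower bounds of~\cite{BC05,ACNN11,NPS18} do depend on the target norm. For $1<p<\infty$, dimension $n^{o(1)}$ was recently obtained for subsets of $L_p$ with the target $\ell_p$~\cite{Ope26}; for $p=1$ a change of norm is unavoidable.
\end{enumerate}

The lower bound also yields a dichotomy. In any infinite-dimensional Banach space, the worst distortion of an $n$-point subset of $\ell_1$ either equals $1$ for all $n$, or is $(\log n)^{1/2-o(1)}$ (Corollary~\ref{c:dichotomy}). Its linear core shows that~\eqref{e:recovery} can require $\exp(\Omega(\sqrt k/C))$ measurements when $\Mc$ is a single $k$-dimensional subspace (Appendix~\ref{s:recovery}).

For constant distortion our two bounds do not match: they place the optimal dimension strictly between polylogarithmic and polynomial, but do not determine it. Also, our hard models are not families of supports, so the results say nothing about the tree- and block-sparse models of~\cite{IR13}.

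\paragraph{Our techniques} The lower bound starts from a linear fact. There is a $k$-dimensional subspace $V\subset\ell_1^N$ that is badly contracted by every low-rank operator with columns of norm at most $1$. This is essentially Pisier's bound on the $K$-convexity constant, and it is in the spirit of the results of Figiel, Johnson and Schechtman~\cite{FJS91}.

The difficulty is to force a non-linear map on a \emph{small} set to behave like such an operator. Bourgain's discretization theorem~\cite{Bou87,GNS12} linearizes embeddings of fine nets. But a net of $\ell_1^N$ has at least $2^N$ points, which is useless here, and a net of $V$ gives no control over the columns. We instead round the vectors of $V$, coordinate by coordinate, to the lattice $\Zbb^N$. The resulting points correspond to the cells of a hyperplane arrangement in $\Rbb^k$, so there are only $(kN)^{O(k)}$ of them, and adjacent cells differ by one standard basis vector. We then smooth the embedding by convolution, as in~\cite{Bou87,Beg99}, and observe that its derivative is a combination of jumps across the hyperplanes. The averaged jumps are the columns we need. Finally, we take $V$ to be a tensor power, which makes $\log N$ negligible compared with $k$ and gives the exponent $1/2$.

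For the upper bound we move the points slightly, without increasing $\ell_1$ distances by more than a factor $1+O(\eps)$, so that their differences become spread over many coordinates. Locally this is done by a conditional expectation, a standard device for $L_1$ (see~\cite{PR75}). The local maps are glued at those scales where balls grow slowly, using the volume-growth estimates familiar from random partitions~\cite{CKR04,FRT04}. After this step a random projection preserves all the inner products that certify the distances, as in the bounds on approximate rank~\cite{LS09}. These inner products define the target norm.

\section{Definitions}
\label{s:def}

All normed spaces are real and non-zero, and $e_1,\dots,e_N$ is the standard basis of $\Rbb^N$. The number of points $n$ is assumed to exceed a large absolute constant. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\begin{definition}[Distortion]
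A metric space $(X,d)$ \emph{embeds with distortion $D$} into a normed space $Y$ if there is a map $f\colon X\to Y$ such that
\begin{equation}
\label{e:distortion}
d(x,y)/D\le\|f(x)-f(y)\|\le d(x,y)\qquad\text{for all }x,y\in X .
\end{equation}
The infimum of such $D$ is denoted by $c_Y(X)$.
\end{definition}

\begin{definition}[$K$-convexity constant]
For $g\colon\set{-1,1}^b\to Y$ let $\Rad g(\omega)=\E_{\omega'}\left[\ip{\omega}{\omega'}\,g(\omega')\right]$, where $\omega'$ is uniform in $\set{-1,1}^b$. The \emph{$K$-convexity constant} $K(Y)\in[1,\infty]$ is the least $K$ such that
\[
\E_\omega\|\Rad g(\omega)\|^2\le K^2\cdot\E_\omega\|g(\omega)\|^2
\]
for all $b$ and all $g$.
\end{definition}

We use three known results.

\begin{theorem}[Pisier~\cite{Pis82,Pis89}]
\label{t:pisier}
If $\dim Y=m$, then $K(Y)=O(\log(m+1))$. If $Y$ is a Banach space with $K(Y)=\infty$, then for all $N$ and $\eps>0$ it has a subspace that is $(1+\eps)$-isomorphic to $\ell_1^N$.
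\end{theorem}

\begin{theorem}[\cite{JL84}, inner product form]
\label{t:jl}
Let $S$ be a finite subset of a Hilbert space with $|S|\ge2$, and let $0<\gamma<1$. There is a linear map $\Pi$ into $\Rbb^m$, where $m=O(\gamma^{-2}\log|S|)$, such that $|\ip{\Pi a}{\Pi a'}-\ip{a}{a'}|\le\gamma\|a\|\|a'\|$ for all $a,a'\in S$.
\end{theorem}

\begin{theorem}[\cite{CNR24}]
\label{t:cnr}
Every $n$-point subset of $\ell_1$ embeds into $\ell_2$ with distortion $O(\sqrt{\log n})$.
\end{theorem}

The last theorem is needed only to show that our lower bound is tight.

\section{Linearization of embeddings}
\label{s:lin}

The next theorem associates a small finite set with a subspace of $\ell_1^N$. An embedding of this set produces a linear map that is bounded on \emph{all} of $\ell_1^N$ and is, on average, not too contracting on the subspace.

\begin{theorem}
\label{t:lin}
Let $k\ge2$, and let $U$ be an $N\times k$ matrix with entries $\pm1$. There is a set $X\subset\ell_1^N$ with $\log|X|=O(k\log(kN))$ that has the following property. Suppose that $X$ embeds into a normed space $Y$ with distortion $D\le k$. Let $v$ be a random vector in $\set{-1,1}^k$ with $\E\|Uv\|_1\ge N$. Then there is a linear map $A\colon\Rbb^N\to Y$ such that
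\[
\max_{j\in[N]}\|Ae_j\|\le1\qquad\text{and}\qquad\E\|AUv\|\ge\frac{\E\|Uv\|_1}{6D}.
\]
\end{theorem}

Let $u_1,\dots,u_N$ be the rows of $U$, and fix distinct numbers $\theta_1,\dots,\theta_N\in(0,1/2)$. Define the rounding map $Q\colon\Rbb^k\to\Zbb^N$ by
\[
Q(x)_j=\left\lfloor\ip{u_j}{x}+\theta_j\right\rfloor .
\]
Rounding changes each coordinate of a difference by less than $1$, so
\begin{equation}
\label{e:round}
\bigl|\,\|Q(x)-Q(x')\|_1-\|U(x-x')\|_1\bigr|\le N .
\end{equation}
Put $R=10k^2$ and $L=kR$, and let
\[
X=Q\left([-2L,2L]^k\right).
\]

\begin{lemma}
\label{l:size}
$\log|X|=O(k\log(kN))$.
\end{lemma}
\begin{proof}
For $x\in[-2L,2L]^k$, the value $Q(x)$ is determined by which of the inequalities $\ip{u_j}{x}+\theta_j\ge t$ hold, where $j\in[N]$ and $t$ is an integer with $|t|\le2kL+1$. There are $h=O(Nk^4)$ such inequalities. Choose one representative $x$ for each point of $X$, and decrease all the thresholds $t$ by a tiny amount. The representatives now lie in distinct open regions of an arrangement of at most $h$ hyperplanes in $\Rbb^k$. Hence $|X|\le\sum_{i\le k}\binom hi\le(h+1)^k$.
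\end{proof}

Let $f\colon X\to Y$ satisfy~\eqref{e:distortion}, and let $F=f\circ Q$. This is a piecewise constant function on $[-2L,2L]^k$, which we now smooth. Let $\xi$ be the sum of two independent random vectors in $[-1/2,1/2]^k$. The first is uniform, and the second has a density that is smooth on $\Rbb^k$. Then $\xi$ has a smooth density $\varphi$ supported in $[-1,1]^k$. Moreover, since $u_j$ has entries $\pm1$, the variable $\ip{u_j}{\xi}$ is uniformly distributed modulo $1$. Let
\[
G(x)=\E F(x-\xi)=\int F(z)\varphi(x-z)\,dz .
\]
As $R+1<L$, the map $G$ is defined and smooth in a neighborhood of the cube $\Lambda'=[-L-R,L+R]^k$. We have $\|U\xi\|_1\le Nk$, so~\eqref{e:distortion} and~\eqref{e:round} give
\begin{equation}
\label{e:close}
\|G(x)-F(x)\|\le Nk+N\le2Nk\qquad\text{for }x\in\Lambda' .
\end{equation}

The key observation is that the derivative of $G$ factors through $\ell_1^N$ with norm at most $1$.

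\begin{lemma}
\label{l:deriv}
For every $x\in\Lambda'$ there is a linear map $A_x\colon\Rbb^N\to Y$ such that $\|A_xe_j\|\le1$ for all $j$, and $\partial_vG(x)=A_xUv$ for all $v\in\Rbb^k$.
\end{lemma}
\begin{proof}
For $j\in[N]$ and $t\in\Zbb$ let $H_{j,t}=\set{z:\ip{u_j}{z}+\theta_j=t}$. These hyperplanes are pairwise distinct. Indeed, $H_{j,t}$ and $H_{j',t'}$ are parallel only if $u_j=\pm u_{j'}$, and for $j\ne j'$ neither $\theta_j-\theta_{j'}$ nor $\theta_j+\theta_{j'}$ is an integer.

The hyperplanes cut the open cube $(-2L,2L)^k$ into convex cells, and $Q$ is constant on each cell. Almost every point $z$ of $H_{j,t}$ in this cube lies on no other hyperplane. Such a point borders exactly two cells. On the cell into which $u_j$ points, $Q$ equals $Q(z)$; on the other one it equals $Q(z)-e_j$. So the jump of $F$ at $z$ is
\[
J_j(z)=f(Q(z))-f(Q(z)-e_j),\qquad\text{and}\qquad\|J_j(z)\|\le\|e_j\|_1=1 .
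\]
The function $\varphi(x-\cdot)$ is supported inside the open cube. Apply the divergence theorem to $\partial_vG(x)=\int F(z)\,(\partial_v\varphi)(x-z)\,dz$ on each cell, and collect the two terms belonging to each facet. Writing $\sigma$ for the surface measure, we get
\[
\partial_vG(x)=\sum_{j\in[N]}\ip{u_j}{v}\,y_j,\qquad
y_j=\sum_{t\in\Zbb}\frac1{\|u_j\|_2}\int_{H_{j,t}}J_j(z)\,\varphi(x-z)\,d\sigma(z).
\]
Set $A_xe_j=y_j$, so that $\partial_vG(x)=A_xUv$. It remains to bound $\|y_j\|$.

Let $\rho$ be the density of $\ip{u_j}{x-\xi}+\theta_j$. It is continuous and compactly supported, and
\[
\rho(t)=\frac1{\|u_j\|_2}\int_{H_{j,t}}\varphi(x-z)\,d\sigma(z).
\]
Since this random variable is uniform modulo $1$, the continuous function $\sum_{t\in\Zbb}\rho(t+\cdot)$ is identically $1$. Therefore $\|y_j\|\le\sum_{t\in\Zbb}\rho(t)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lin}]
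Let $\Lambda=[-L,L]^k$. For $x\in\Lambda$ and $v\in\set{-1,1}^k$, the segment from $x$ to $x+Rv$ lies in $\Lambda'$. By~\eqref{e:distortion}, \eqref{e:round}, \eqref{e:close} and $D\le k$,
\[
\|G(x+Rv)-G(x)\|\ge\frac{R\|Uv\|_1-N}{D}-4Nk\ge\frac{R\|Uv\|_1-5Nk^2}{D}=\frac RD\left(\|Uv\|_1-\frac N2\right).
\]
The expectation of the right-hand side over $v$ is at least $R\cdot\E\|Uv\|_1/(2D)$. On the other hand, by Lemma~\ref{l:deriv},
\[
\int_\Lambda\|G(x+Rv)-G(x)\|\,dx\le\int_0^R\!\!\int_\Lambda\|\partial_vG(x+tv)\|\,dx\,dt\le R\int_{\Lambda'}\|A_xUv\|\,dx .
\]
The ratio of the volumes of $\Lambda'$ and $\Lambda$ is $(1+1/k)^k<3$. Hence some $x\in\Lambda'$ satisfies $\E\|A_xUv\|\ge\E\|Uv\|_1/(6D)$, and we take $A=A_x$. The size of $X$ is bounded in Lemma~\ref{l:size}.
\end{proof}

\section{Lower bounds for arbitrary target norms}
\label{s:lower}

All our lower bounds for embeddings follow from one theorem.

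\begin{theorem}
\label{t:lower}
There is an absolute constant $c>0$ such that for every $n$ some $n$-point set $X\subset\ell_1$ satisfies
\[
c_Y(X)\ge c\cdot\frac{(\ln n)^{\frac12-\frac1{2s+2}}}{(4K(Y))^s}
\]
for every normed space $Y$ and every integer $s\ge1$.
\end{theorem}

We first describe the matrices to which Theorem~\ref{t:lin} is applied. Fix integers $b\ge3$ and $s\ge1$, and let $k=b^s$ and $N=2^{bs}$. Identify $[N]$ with the set of tuples $\omega=(\omega_1,\dots,\omega_s)$, where $\omega_i\in\set{-1,1}^b$. Let $U=U_{b,s}$ be the $N\times k$ matrix with rows
\[
u_\omega=\omega_1\otimes\dots\otimes\omega_s\in\set{-1,1}^k .
\]
Note that $\ip{u_\omega}{u_{\omega'}}=\prod_{i=1}^s\ip{\om_i}{\omega_i'}$.

\begin{lemma}
\label{l:linear}
Let $v=u_\omega$ for a uniformly random $\omega$. Then $\E\|Uv\|_1\ge N(b/3)^{s/2}$, while every linear map $A\colon\Rbb^N\to Y$ with $\max_j\|Ae_j\|\le1$ satisfies $\E\|AUv\|\le N\cdot K(Y)^s$.
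\end{lemma}
\begin{proof}
Let $S$ be a sum of $b$ independent random signs. Then $\E S^2=b$ and $\E S^4\le3b^2$, so H\"older's inequality gives $\E|S|\ge(\E S^2)^{3/2}/(\E S^4)^{1/2}\ge\sqrt{b/3}$. For each $\omega$,
\[
\|Uu_\omega\|_1=N\cdot\E_{\omega'}\prod_{i=1}^s|\ip{\omega_i}{\omega_i'}|=N\,(\E|S|)^s\ge N(b/3)^{s/2}.
\]

For the second claim put $g(\omega')=Ae_{\omega'}$, and let $\Rad_i$ be the operator $\Rad$ acting on the $i$-th variable. Then
\[
AUu_\omega=\sum_{\omega'}\ip{u_\omega}{u_{\omega'}}\,g(\omega')=N\cdot(\Rad_1\cdots\Rad_s\,g)(\omega).
\]
Apply the definition of $K(Y)$ with the other variables fixed, and then average over them. This shows that each $\Rad_i$ increases the quantity $(\E\|g(\omega)\|^2)^{1/2}$ by a factor of at most $K(Y)$. Initially this quantity is at most $1$, and the claim follows.
\end{proof}

\begin{lemma}
\label{l:bs}
There is an absolute constant $C_0\ge1$ such that for all $b\ge3$ and $s\ge1$ some set $X_{b,s}\subset\ell_1$ with $\ln|X_{b,s}|\le C_0\,s\,b^{s+1}$ satisfies
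\[
c_Y(X_{b,s})\ge\frac{(b/3)^{s/2}}{6K(Y)^s}\qquad\text{for every normed space }Y .
\]
\end{lemma}
\begin{proof}
Let $X_{b,s}$ be the set given by Theorem~\ref{t:lin} for $U_{b,s}$. The size bound holds because $k\log(kN)=O(b^s\cdot bs)$. Suppose that $X_{b,s}$ embeds into $Y$ with distortion $D$. If $D>k=b^s$, there is nothing to prove. Otherwise Theorem~\ref{t:lin} applies to the random vector $v$ of Lemma~\ref{l:linear}, and the resulting map $A$ satisfies
\[
\frac{N(b/3)^{s/2}}{6D}\le\E\|AUv\|\le N\cdot K(Y)^s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Let $\lambda=(\ln n)/(2C_0)$ and $b_s=\lfloor(\lambda/s)^{1/(s+1)}\rfloor$. There are fewer than $\sqrt n$ values of $s$ with $b_s\ge3$, and for each of them $|X_{b_s,s}|\le e^{C_0\lambda}=\sqrt n$. Let $X$ be the union of these sets, padded with arbitrary points to size $n$. We claim that for every $s\ge1$,
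\begin{equation}
\label{e:claim}
c_Y(X)\ge\frac{\lambda^{s/(2s+2)}}{6\,(4K(Y))^s}.
\end{equation}
If $b_s\ge3$, then $b_s\ge\frac12(\lambda/s)^{1/(s+1)}$. Using $s\le2^s$, we get
\[
(b_s/3)^{s/2}\ge6^{-s/2}s^{-1/2}\lambda^{s/(2s+2)}\ge4^{-s}\lambda^{s/(2s+2)},
\]
and~\eqref{e:claim} follows from Lemma~\ref{l:bs}. If $b_s<3$, then $\lambda<s3^{s+1}$. So $\lambda^{s/(2s+2)}\le s^{1/2}3^{s/2}\le4^s$, and~\eqref{e:claim} is trivial. Since $\frac s{2s+2}=\frac12-\frac1{2s+2}$, the theorem holds with $c=1/(6\sqrt{2C_0})$.
\end{proof}

The case $s=1$ gives the bound for small distortion.

\begin{corollary}
\label{c:const}
There is an $n$-point subset of $\ell_1$ that embeds with distortion $D$ into an $m$-dimensional normed space only if $\log(m+1)=\Omega\bigl((\log n)^{1/4}/D\bigr)$.
\end{corollary}
\begin{proof}
Theorem~\ref{t:lower} gives $K(Y)=\Omega((\log n)^{1/4}/D)$. Now use Theorem~\ref{t:pisier}.
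\end{proof}

Large values of $s$ give the tight exponent for small dimension.

\begin{corollary}
\label{c:tight}
Let $D(n,m)$ be the infimum of all $D$ such that every $n$-point subset of $\ell_1$ embeds with distortion $D$ into some $m$-dimensional normed space. Let $C_1$ be a large absolute constant. If $C_1\log n\le m\le\exp((\log n)^{o(1)})$, then
\[
(\log n)^{1/2-o(1)}\le D(n,m)\le O\bigl(\sqrt{\log n}\bigr).
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{t:pisier}, every $m$-dimensional $Y$ has $K(Y)\le(\log n)^{o(1)}$. So Theorem~\ref{t:lower} gives $D(n,m)\ge(\log n)^{1/2-1/(2s+2)-o(1)}$ for each fixed $s$, which is the lower bound. The upper bound follows from Theorems~\ref{t:cnr} and~\ref{t:jl}.
\end{proof}

\begin{corollary}
\label{c:dichotomy}
Let $Y$ be an infinite-dimensional Banach space, and let $D_Y(n)$ be the supremum of $c_Y(X)$ over all $n$-point sets $X\subset\ell_1$. Then either $D_Y(n)=1$ for all $n$, or
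\[
(\log n)^{1/2-o(1)}\le D_Y(n)\le O\bigl(\sqrt{\log n}\bigr).
\]
\end{corollary}
\begin{proof}
Every finite subset of $\ell_1$ is isometric to a subset of some $\ell_1^N$. So if $K(Y)=\infty$, the first alternative holds by Theorem~\ref{t:pisier}. If $K(Y)<\infty$, the lower bound follows from Theorem~\ref{t:lower}, as above. The upper bound follows from Theorem~\ref{t:cnr} and Dvoretzky's theorem (see~\cite{Pis89}), by which $Y$ contains $2$-isomorphic copies of $\ell_2^n$ for all $n$.
\end{proof}

\section{Upper bounds for arbitrary target norms}
\label{s:upper}

We now show that the lower bound of Corollary~\ref{c:const} cannot be made polynomial in $n$.

\begin{theorem}
\label{t:upper}
For $0<\eps<1/2$, every $n$-point subset of $\ell_1$ embeds with distortion $1+\eps$ into a normed space of dimension
\[
n^{O\left((1/\eps+\log\log\log n)/\log\log n\right)} .
\]
\end{theorem}

A finite $\ell_1$ metric is a non-negative combination of cut metrics. So we may assume that $X$ is a set of $\set{0,1}$-valued functions on a finite measure space $(I,\mu)$, with $d(x,y)=\|x-y\|_1$. In this section, norms and inner products of functions on $I$ are taken with respect to $\mu$. We often use the inequality
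\begin{equation}
\label{e:interp}
\|g\|_2^2\le\|g\|_1\,\|g\|_\infty .
\end{equation}
Let $B(x,r)$ denote a closed ball in $X$, and define the growth rate
\[
\nu_x(r)=\ln\frac{|B(x,2r)|}{|B(x,r/4)|}.
\]
Call a number \emph{dyadic} if it is an integer power of $2$. By telescoping, the sum of $\nu_x(r)$ over all dyadic $r$ is at most $3\ln n$.

We need the following partition of unity, a variant of the estimates in~\cite{CKR04,FRT04}. It is proved in Appendix~\ref{s:partition}.

\begin{lemma}
\label{l:partition}
For $r>0$ and $x\in X$ there is a probability distribution $p^r_x$ on $B(x,r)$ such that, whenever $d(x,y)\le r/4$,
\[
\sum_{c\in X}|p^r_x(c)-p^r_y(c)|\le8\,\nu_x(r)\,\frac{d(x,y)}r .
\]
\end{lemma}

The main step treats one distance scale $R$.

\begin{lemma}
\label{l:smooth}
There is $\Gamma\ge1$ with $\Gamma\le n^{O((1/\eps+\log\log\log n)/\log\log n)}$ such that for every $R>0$ some map $\Phi_R\colon X\to[0,1]^I$ satisfies, for all $x,y\in X$,
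\begin{enumerate}
\item[(a)] $\|\Phi_R(x)-x\|_1\le\eps R$;
\item[(b)] $\|\Phi_R(x)-\Phi_R(y)\|_1\le(1+21\eps)\,d(x,y)$;
\item[(c)] $\|\Phi_R(x)-\Phi_R(y)\|_2\le\Gamma\,d(x,y)/\sqrt R$.
\end{enumerate}
\end{lemma}

The identity map satisfies (a) and (b). It fails (c) for very close pairs, because $\|x-y\|_2=\sqrt{d(x,y)}$.

\begin{proof}
Replacing $\mu$ by $\mu/R$, we may assume that $R=1$. Set
\[
M=\lceil\sqrt{\ln n}\,\rceil,\qquad J=4\lceil\log_Mn\rceil,\qquad\ell=\max\set{\frac1\eps,\ \ln\frac{40\ln M}\eps},\qquad\eta=e^{-2\ell},
\]
and let $r_j=\eta^j$. Note that $\sqrt\eta\le\eps/(40\ln M)\le\eps/40$.

For $j\in[J]$, define the set of points around which balls grow slowly at scale $r_j$:
\[
G_j=\set{x\in X:\ |B(x,r_{j-1})|\le M\,|B(x,r_{j+1})|}.
\]
The product of the ratios $|B(x,r_{j-1})|/|B(x,r_{j+1})|$ over $j\in[J]$ is at most $n^2$. So every $x$ belongs to $G_j$ for at least $J/2$ values of $j$. Let
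\[
t_j(x)=r_{j+1}+\dist(x,G_j),\qquad W_j=\set{x\in X:\ t_j(x)\le\sqrt\eta\,r_j},
\]
with $t_j=\infty$ if $G_j$ is empty. If $x\in W_j$ and $x'$ is a nearest point of $G_j$, then $B(x',r_{j+1})\subseteq B(x,r_j/4)$ and $B(x,2r_j)\subseteq B(x',r_{j-1})$. Hence
\begin{equation}
\label{e:growth}
\nu_x(r_j)\le\ln M\qquad\text{for }x\in W_j .
\end{equation}

\medskip\noindent\emph{Step 1: local linear maps.}
Fix $j\in[J]$ and $c\in X$. Let $Z$ be a maximal subset of $G_j\cap B(c,3r_j)$ with pairwise distances greater than $2r_{j+1}$. The balls $B(z,r_{j+1})$, $z\in Z$, are disjoint. If $z_0$ is the center of the smallest one, they all lie in $B(z_0,7r_j)\subseteq B(z_0,r_{j-1})$. Since $z_0\in G_j$, we get $|Z|\le M$.

The functions in $Z$ thus split $I$ into at most $2^M$ atoms, on each of which they are all constant. Call an atom \emph{heavy} if its measure is at least $2^{-M}r_{j+1}$. The other atoms have total measure at most $r_{j+1}$. Let $P_{j,c}$ be the linear operator that replaces a function by its average on each heavy atom, and by $0$ elsewhere. It maps $[0,1]^I$ to itself, and by~\eqref{e:interp},
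\begin{equation}
\label{e:Pnorm}
\|P_{j,c}\,g\|_1\le\|g\|_1,\qquad\|P_{j,c}\,g\|_2\le(2^M/r_{j+1})^{1/2}\,\|g\|_1 .
\end{equation}
Also $\|P_{j,c}\,z-z\|_1\le r_{j+1}$ for $z\in Z$.

Suppose that $x\in W_j$ and $d(x,c)\le2r_j$. A point of $G_j$ nearest to $x$ then lies in $B(c,3r_j)$, so it is within $2r_{j+1}$ of some $z\in Z$. Therefore
\begin{equation}
\label{e:Papprox}
\|P_{j,c}\,x-x\|_1\le2\,d(x,z)+r_{j+1}\le5\,t_j(x).
\end{equation}

\medskip\noindent\emph{Step 2: gluing at one radius.}
For $x\in W_j$ let $S_j(x)=\sum_cp_x^{r_j}(c)\,P_{j,c}\,x$. By~\eqref{e:Papprox},
\begin{equation}
\label{e:Sapprox}
\|S_j(x)-x\|_1\le5\,t_j(x)\le\eps r_j/8 .
\end{equation}
Let $x,y\in W_j$ and $\delta=d(x,y)$. We claim that
\begin{equation}
\label{e:Slip}
\|S_j(x)-S_j(y)\|_1\le(1+\eps)\,\delta .
\end{equation}
For $\delta>r_j/4$ this follows from~\eqref{e:Sapprox}. For $\delta\le r_j/4$ write
\[
S_j(x)-S_j(y)=\sum_cp_y^{r_j}(c)\,P_{j,c}(x-y)+\sum_c\bigl(p_x^{r_j}(c)-p_y^{r_j}(c)\bigr)(P_{j,c}\,x-x).
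\]
Only centers $c\in B(x,2r_j)$ occur here. The first sum has $L_1$ norm at most $\delta$. By Lemma~\ref{l:partition}, \eqref{e:growth} and~\eqref{e:Papprox}, the second has $L_1$ norm at most $(8\delta\ln M/r_j)\cdot5\sqrt\eta\,r_j\le\eps\delta$. This proves~\eqref{e:Slip}.

By~\eqref{e:interp} and~\eqref{e:Papprox} we have $\|P_{j,c}\,x-x\|_2\le1$. So the same decomposition and~\eqref{e:Pnorm} give
\begin{equation}
\label{e:Stwo}
\|S_j(x)-S_j(y)\|_2=O(2^M\delta/r_{j+1})\qquad\text{if }\delta\le r_j/4 .
\end{equation}

\medskip\noindent\emph{Step 3: gluing the radii.}
Define the following functions on $X$:
\[
\beta_j=\max\set{0,\ 1-\frac1\ell\ln\frac{t_j}{r_{j+1}}},\qquad
\gamma_j=\min\Bigl\{1,\ \frac2J\sum_{1\le i\le j}\beta_i\Bigr\},\qquad
\alpha_j=\gamma_j-\gamma_{j-1}.
\]
We have $\beta_j=1$ on $G_j$ and $\beta_j=0$ outside $W_j$. So $\gamma_0=0$ and $\gamma_J=1$. The weights $\alpha_j$ are thus non-negative and sum to $1$, and $\alpha_j$ vanishes outside $W_j$. Put
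\[
\Phi(x)=\sum_{j\in[J]}\alpha_j(x)\,S_j(x).
\]
Property (a) follows from~\eqref{e:Sapprox}.

Let $x,y\in X$ and $\delta=d(x,y)$. Since $t_i$ is $1$-Lipschitz, $\beta_i(x)-\beta_i(y)\le\delta/(\ell\,t_i(x))$. In particular, $|\beta_i(x)-\beta_i(y)|\le\delta/(\ell\,r_{i+1})$. For $x\in W_j$ we have $\sum_{i<j}1/r_{i+1}\le2/r_j\le1/t_j(x)$, and so $|\gamma_{j-1}(x)-\gamma_{j-1}(y)|\le2\delta/(J\ell\,t_j(x))$. As $\alpha_j=\min\set{2\beta_j/J,\ 1-\gamma_{j-1}}$, we conclude that
\begin{equation}
\label{e:alpha}
\alpha_j(x)-\alpha_j(y)\le\frac{2\delta}{J\ell\,t_j(x)}\qquad\text{for }x\in W_j .
\end{equation}
Let $\kappa_j=\min\set{\alpha_j(x),\alpha_j(y)}$. Omitting all terms with a zero coefficient, we can write
\begin{align*}
\Phi(x)-\Phi(y)={}&\sum_j\kappa_j\bigl(S_j(x)-S_j(y)\bigr)+\Bigl(1-\sum_j\kappa_j\Bigr)(x-y)\\
&+\sum_j(\alpha_j(x)-\kappa_j)\bigl(S_j(x)-x\bigr)-\sum_j(\alpha_j(y)-\kappa_j)\bigl(S_j(y)-y\bigr).
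\end{align*}
By~\eqref{e:Slip}, the first line on the right has $L_1$ norm at most $(1+\eps)\delta$. By~\eqref{e:Sapprox} and~\eqref{e:alpha}, each sum in the second line has $L_1$ norm at most $10\delta/\ell\le10\eps\delta$. This proves (b).

We prove (c) with $\Gamma=O(2^M/r_{J+1})$. If $\delta>r_J/4$, then (b) and~\eqref{e:interp} give $\|\Phi(x)-\Phi(y)\|_2=O(\sqrt\delta)=O(\delta/\sqrt{r_J})$. If $\delta\le r_J/4$, the first sum in the decomposition is bounded by~\eqref{e:Stwo}. In each of the other three terms, the vectors have $L_2$ norm at most $1$ by~\eqref{e:interp}, and the coefficients add up to $1-\sum_j\kappa_j$. By~\eqref{e:alpha}, this is at most $2\delta/r_{J+1}$. Finally,
\[
\log\Gamma=O(M+J\ell)=O\left(\frac{\log n}{\log\log n}\Bigl(\frac1\eps+\log\log\log n\Bigr)\right).\qedhere
\]
\end{proof}

It remains to combine the scales. There can be about $n$ of them, so they have to share their dimensions.

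\begin{proof}[Proof of Theorem~\ref{t:upper}]
It suffices to obtain distortion $1+O(\eps)$ for all sufficiently small $\eps$.

For a map $g$ from $X$ to a normed space, let $\Ac_rg(x)=\sum_cp^r_x(c)\,g(c)$. Fix distinct $x,y\in X$, let $\delta=d(x,y)$, and put
\[
a_r=\begin{cases}2r/\delta&\text{if }r<4\delta,\\16\,\nu_x(r)&\text{if }r\ge4\delta.\end{cases}
\]
The sum of $a_r$ over all dyadic $r$ is $O(\log n)$. If $g$ is $1$-Lipschitz, then $\|\Ac_rg(x)-g(x)\|\le r$ and
\begin{equation}
\label{e:avg}
\|\Ac_rg(x)-\Ac_rg(y)\|\le\bigl(\mathbf 1[r<4\delta]+a_r\bigr)\,\delta .
\end{equation}
For $r<4\delta$ this is the triangle inequality. For $r\ge4\delta$, write the difference as $\sum_c(p^r_x(c)-p^r_y(c))(g(c)-g(x))$, and use Lemma~\ref{l:partition} together with $d(c,x)\le2r$.

Let $T=\lceil\eps^{-1}\ln n\rceil$. For dyadic $R$ define
\[
\Psi_R=\frac1T\sum_{i=1}^T\Ac_{R/2^i}\,\Phi_R,\qquad
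q_R=\frac1T\sum_{i=1}^T\bigl(\mathbf 1[R/2^i<4\delta]+a_{R/2^i}\bigr).
\]
Then $q_R\le1+O(\eps)$ and $\sum_{R\ge\delta}q_R\le T+2+O(\log n)=O(T)$. The map $\Psi_R$ takes values in $[0,1]^I$. By Lemma~\ref{l:smooth} and~\eqref{e:avg},
\begin{align}
\|\Psi_R(x)-x\|_1&=O(\eps R),\label{e:Psi0}\\
\|\Psi_R(x)-\Psi_R(y)\|_1&\le(1+O(\eps))\,\delta,\label{e:Psi1}\\
\sqrt R\,\|\Psi_R(x)-\Psi_R(y)\|_2&\le\Gamma q_R\,\delta.\label{e:Psi2}
\end{align}

Consider the finitely many dyadic $R$ for which some distance in $X$ lies in $[R,2R)$. Let $\Psi(x)=(\sqrt R\,\Psi_R(x))_R$, a vector in the orthogonal sum of the corresponding copies of $L_2(\mu)$. Using~\eqref{e:Psi2} for $R\ge\delta$, and \eqref{e:interp} with~\eqref{e:Psi1} for $R<\delta$, we get
\begin{equation}
\label{e:Psi}
\|\Psi(x)-\Psi(y)\|^2\le\Gamma^2\delta^2\sum_{R\ge\delta}q_R^2+O(\delta)\sum_{R<\delta}R=O(\Gamma^2T^2\delta^2).
\end{equation}

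For each pair $(x,y)$ with $R\le d(x,y)<2R$, let $w_{xy}$ be the vector that equals $(x-y)/\sqrt R$ in the summand $R$ and vanishes in the others. Then $\|w_{xy}\|\le\sqrt2$, and
\[
\ip{w_{xy}}{\Psi(x')-\Psi(y')}=\ip{x-y}{\Psi_R(x')-\Psi_R(y')} .
\]
Since $\|x-y\|_\infty\le1$, \eqref{e:Psi1} bounds the absolute value of this expression by $(1+O(\eps))\,d(x',y')$ for all $x',y'\in X$. For $(x',y')=(x,y)$ the expression is at least $(1-O(\eps))\,d(x,y)$, by~\eqref{e:Psi0} and the identity $\ip{x-y}{x-y}=d(x,y)$.

Apply Theorem~\ref{t:jl} with $\gamma=\eps/(\Gamma T)$ to all the vectors $w_{xy}$ and $\Psi(x')-\Psi(y')$. By~\eqref{e:Psi}, the resulting map $\Pi$ changes each of the above inner products by $O(\eps)\,d(x',y')$. Equip $\Rbb^m$ with the seminorm
\[
\|z\|=\max_{x\ne y}|\ip{\Pi w_{xy}}{z}|,
\]
and pass to the quotient by its kernel. Then $\|\Pi\Psi(x')-\Pi\Psi(y')\|=(1\pm O(\eps))\,d(x',y')$ for all $x',y'\in X$. The dimension is at most $m=O(\Gamma^2\eps^{-4}\log^3n)$, which is within the stated bound.
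\end{proof}

\appendix

\section{Recovery is RIP-$1$ for an arbitrary norm}
\label{s:recovery}

The following equivalence is known~\cite{CDD09,BDP14}, and its second half is the decoding argument of~\cite{IR13}. We give the short proof.

\begin{lemma}
\label{l:equiv}
Let $\Mc\subseteq\Rbb^N$ be closed and non-empty, and let $A$ be a matrix with $N$ columns. If $A$ admits recovery with the guarantee~\eqref{e:recovery}, then some norm on the range of $A$ satisfies
\begin{equation}
\label{e:genrip}
\|Az\|\le\|z\|_1\ \text{ for }z\in\Rbb^N,\qquad\|Ax-Ax'\|\ge\|x-x'\|_1/D\ \text{ for }x,x'\in\Mc,
\end{equation}
with $D=C+1$. Conversely, \eqref{e:genrip} implies~\eqref{e:recovery} with $C=2D+1$.
\end{lemma}
\begin{proof}
Define $\|y\|=\min\set{\|z\|_1:Az=y}$, so that the first condition holds. Let $x,x'\in\Mc$ and $Az=Ax-Ax'$. The signals $x$ and $x'+z$ have the same sketch, and $x$ must be recovered exactly. So $\|x'+z-x\|_1\le C\|z\|_1$, which gives $\|x-x'\|_1\le(C+1)\|z\|_1$.

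Conversely, given $Ax$, output a point $x^*\in\Mc$ that minimizes $\|Ax-Ax^*\|$. For every $x'\in\Mc$,
\[
\|x'-x^*\|_1\le D\|Ax'-Ax^*\|\le2D\|Ax-Ax'\|\le2D\|x-x'\|_1 ,
\]
and the triangle inequality finishes the proof.
\end{proof}

If $\Mc$ is a $k$-dimensional subspace, then $k$ measurements give the best $\ell_2$ approximation of $x$ in $\Mc$ exactly. The situation in $\ell_1$ is very different. The next statement is Pisier's inequality in the language of recovery.

\begin{corollary}
For every $k\ge3$ there is a $k$-dimensional subspace $\Mc$ such that any matrix with the guarantee~\eqref{e:recovery}, where $C\ge1$, has $m$ rows with $\log(m+1)=\Omega(\sqrt k/C)$.
\end{corollary}
\begin{proof}
Let $\Mc$ be the column space of $U_{k,1}$, and let $Y$ be the range of $A$ with the norm from Lemma~\ref{l:equiv}. Lemma~\ref{l:linear} and~\eqref{e:genrip} give $K(Y)\ge\sqrt{k/3}/(C+1)$. Now apply Theorem~\ref{t:pisier}.
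\end{proof}

\section{Proof of Lemma~\ref{l:partition}}
\label{s:partition}

To sample from $p_x^r$, choose $t$ uniformly in $[r/2,r]$, and then choose a uniformly random point of $B(x,t)$. Let $\delta=d(x,y)\le r/4$ and $h(t)=\ln|B(x,t)|$.

Both $B(x,t)$ and $B(y,t)$ contain $B(x,t-\delta)$ and are contained in $B(x,t+\delta)$. So the $\ell_1$ distance between the uniform distributions on these two balls is at most
\[
2\left(1-\frac{|B(x,t-\delta)|}{|B(x,t+\delta)|}\right)\le2\bigl(h(t+\delta)-h(t-\delta)\bigr).
\]
Averaging over $t$ and using that $h$ is non-decreasing, we get
\begin{align*}
\sum_c|p^r_x(c)-p^r_y(c)|&\le\frac4r\left(\int_{r-\delta}^{r+\delta}h(t)\,dt-\int_{r/2-\delta}^{r/2+\delta}h(t)\,dt\right)\\
&\le\frac{8\delta}r\bigl(h(2r)-h(r/4)\bigr)=8\,\nu_x(r)\,\frac\delta r .
\end{align*}

\end{document}
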